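\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\Frechet}{Fr\'echet}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dF}{d_{\mathrm F}}
\newcommand{\dD}{d_{\mathrm{dF}}}
\newcommand{\clip}[2]{\left\langle #2\right\rangle_{#1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\gate}{\operatorname{gate}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\bend}{\operatorname{bend}}
\newcommand{\steep}{\operatorname{steep}}
\newcommand{\bent}{\operatorname{bent}}
\newcommand{\Dict}{\mathcal{D}}
\newcommand{\Fam}{\mathcal{F}}
\newcommand{\Os}{O^*}

\title{Approximating the \Frechet{} Distance of Arbitrary Curves within a Quasi-Polylogarithmic Factor in Almost Linear Time}
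\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that approximates the \Frechet{} distance of two arbitrary polygonal curves with $n$ vertices, in any fixed dimension, within a factor of $2^{O((\log\log n)^3)}$ in time $n\cdot 2^{O((\log\log n)^3)}$. The same bounds hold for the discrete \Frechet{} distance. Within this running time, published algorithms guarantee only a polynomial factor. The algorithm repeatedly discards most positions on the two curves, in a way that is consistent with every good matching between them. Only $O(\log\log n)$ such rounds are needed.
\end{abstract}

\section{Introduction}

The \Frechet{} distance is a standard way to compare trajectories, time series and other curves whose order matters. Two points travel along the two curves without moving backwards, and the distance is the least $\delta$ for which they can stay within $\delta$ of each other throughout. Computing it takes roughly quadratic time. We ask how well it can be approximated in little more than the time needed to read the input.

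\paragraph{Previous results.}
Alt and Godau \cite{AG95} compute the distance of curves with $n$ vertices in $O(n^2\log n)$ time. Later work has saved logarithmic factors, see \cite{CH26}. Under the Orthogonal Vectors Hypothesis, no strongly subquadratic algorithm computes it exactly \cite{Bri14} or within a constant factor below $3$ \cite{BOS19}.

Our starting point is the paper of Driemel, Har-Peled and Wenk \cite{DHW12}. They obtained a $(1+\eps)$-approximation in near linear time for $c$-packed curves, by showing that simplification leaves such curves with a sparse free space. Their bounds were refined in \cite{BK17,BDHR26}.

For arbitrary curves, a polynomial saving in time long required a polynomial approximation factor \cite{BM16,CR18,HKOS23}. Cheng, Huang and Zhang \cite{CHZ25} gave the first constant factor in strongly subquadratic time, and improvements followed \cite{LW26,HO26,Kat26}. The result closest to ours is due to Huang, Wang and Zhang \cite{HWZ26}. For every fixed $\eps>0$, they achieve the factor $\exp(\exp(O(\eps^{-1}\log(2/\eps))))$ in $O(n^{1+\eps})$ time. Even if $\eps$ is allowed to shrink with $n$, this bound exceeds $n$ before the running time drops to $n^{1+1/\log\log n}$.

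\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|l|}
\hline
Approximation factor & Running time & Source\\
\hline\hline
$1$ & $O(n^2\log n)$ & \cite{AG95}\\
$3+\eps$ & $\widetilde O(n^{5/3})$ & \cite{HO26}\\
$\exp(\exp(O(\eps^{-1}\log(2/\eps))))$ & $O(n^{1+\eps})$ & \cite{HWZ26}\\
$O(\alpha)$, for $1\le\alpha\le n$ & $O((n^2/\alpha)\log^3 n)$ & \cite{HKOS23}\\
$O(\alpha)$, discrete distance only & $O(n\log n+n^2/\alpha^2)$ & \cite{CR18}\\
\hline
$2^{O((\log\log n)^3)}$ & $n\cdot2^{O((\log\log n)^3)}$ & Theorems~\ref{thm:main} and~\ref{thm:discrete}\\
\hline
\end{tabular}
\caption{Algorithms for arbitrary curves with $n$ vertices in fixed dimension.}
\label{tab:results}
\end{table}

\paragraph{Our results.}
We show that the approximation factor and the time spent per vertex can both be $2^{O((\log\log n)^3)}$, with no assumption on the curves. See Table~\ref{tab:results}. For fixed $\eps$, the algorithm of \cite{HWZ26} has a better factor and is polynomially slower.

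Recent algorithms replace a subcurve by a similar one that has already been processed. Each level of replacement multiplies the error, so only a few levels can be afforded. We never replace a subcurve. Instead we maintain a \emph{skeleton}, which is a set of live positions on the curves together with a dictionary of patterns, called \emph{letters}, that lead from live positions to live positions. Every choice is recorded by a \emph{stable} function, one that changes by at most $1$ across any matching of width $1$. Thus the two curves are treated consistently although the matching is unknown.

The main step shrinks a skeleton of size $N$ to size about $N/M$ in time about $M^2N$. For a group of windows on the curves, it tries to describe all subcurves by about $M$ letters. A letter that is rare in the group splits off a smaller group. If many letters are common, then one of them starts at few positions, and these positions stay live. Otherwise the description succeeds, and the windows can be crossed in a few hops. Inside this step the errors add up over the scales instead of multiplying. A smaller skeleton lets us afford a larger $M$, so the sizes fall doubly exponentially and the error is multiplied only $O(\log\log n)$ times.

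Several ingredients have well-known ancestors. Consistent selection of positions underlies locally consistent parsing \cite{SV94} and synchronizing sets \cite{KK19}, which rely on exact equality of substrings. The recursion on common and rare features is in the spirit of Indyk's near neighbor structure for $\ell_\infty$ \cite{Ind01}. Lemma~\ref{lem:split} is a form of ball growing \cite{AP90}. Letters are stored like the reachability structures of Alt and Godau \cite{AG95}, which are also central to \cite{HO26,HWZ26}.

\paragraph{Organization.}
Section~\ref{sec:prelim} introduces stable functions, windows and letters. Section~\ref{sec:alg} gives the algorithm for sequences with short steps. Section~\ref{sec:curves} reduces polygonal curves to such sequences, and Section~\ref{sec:concl} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and Definitions}

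We use the real RAM with the floor function. The dimension $d$ is fixed, so at the cost of a constant factor we let $\|\cdot\|$ be the maximum norm. A \emph{matching} of two curves is a pair of continuous nondecreasing surjective parameterizations, and its \emph{width} is the largest distance between simultaneous points. The \Frechet{} distance $\dF$ is the least width, which is attained for polygonal curves.

A \emph{coupling} of two sequences is a chain of index pairs from the first pair to the last, in which each index grows by $0$ or $1$ per step. The discrete \Frechet{} distance $\dD$ is the least width of a coupling. Any chain of pairs that mentions every index of both sequences is a coupling.

We write $\clip{r}{y}=\min(r,\max(0,y))$. Logarithms are binary, and the input size $n$ exceeds a sufficiently large constant. Put
\[
L=\lceil10\log n\rceil,\qquad H=40L^3,\qquad D=4HL .
\]
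Section~\ref{sec:decide} fixes an even integer $A=2^{O((\log\log n)^3)}$ that depends only on $n$. It is at least $100$ times each of the quantities $D,S,r,\delta,\mu,\lambda,\sigma,E$ used below. The notation $\Os(\cdot)$ hides a factor $A^{O(1)}$.

\subsection{Walks and Stable Functions}

The \emph{cone} is the half-space $\R^{d+1}\times[0,\infty)$ with its boundary collapsed to one point, the \emph{apex}. Its metric is
\[
\dist\bigl((p,y),(p',y')\bigr)=\min\bigl(y+y',\ \max(\|p-p'\|,|y-y'|)\bigr),
\]
and we call $y$ the \emph{height}. A \emph{walk} is a sequence of points of the cone in which consecutive points are at distance at most $1$.

Until Section~\ref{sec:curves} we consider two walks $P$ and $Q$. Their indices are called \emph{positions}, and $T(t)$ is the point at position $t$. There are at most $m$ positions in total, where $n\le m\le n^2$. Let $h_*(t)$ be the distance from $T(t)$ to the nearest of the four endpoints of the walks, rounded up. We assume:
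\begin{itemize}
\item[(W1)] only $\Os(1)$ different heights occur;
\item[(W2)] only $\Os(1)$ positions have $h_*(t)\le A$.
\end{itemize}

A \emph{piece} is an interval $[a,b]$ of positions of one walk, with $a\le b$. A coupling is \emph{good} if it has width at most $1$ and couples one of the walks with the other or with itself. The two positions in a pair of a good coupling are \emph{partners}. Pieces $[a,b]$ and $[a',b']$ are partners if $(a,a')$ and $(b,b')$ belong to the same good coupling.

\begin{defn}
An integer-valued function on positions, or on pieces, is \emph{stable} if its values on any two partners differ by at most $1$.
\end{defn}

For example, $h_*$ is stable. Consecutive positions are partners, by the coupling $(1,1),(2,1),(2,2),\dots$. Hence a stable function changes by at most $1$ per step.

\subsection{Windows}

A good coupling can distort the number of positions in a piece arbitrarily. We therefore measure length differently.

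\begin{lemma}\label{lem:clock}
Let $\eps=1/(200A)$. In $\Os(m)$ time one can compute a \emph{clock} $x(t)$, which starts at $0$ on each walk and grows by an amount in $[0,1]$ per step, with the following properties. Call $x(b)-x(a)$ the \emph{length} of $[a,b]$.
\begin{enumerate}
\item[(i)] The lengths $s,s'$ of partner pieces satisfy $s\le(1+3\eps)s'+2$.
\item[(ii)] A piece of length at most $12A$ has diameter at most $A^5$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\kappa_\rho(a,b)$ be the largest number of pairs $a\le t_1<t_1'\le t_2<t_2'\le\dots\le b$ with $\dist(T(t_i),T(t_i'))\ge\rho$. Let $\rho^*=200AL+2$, and let $w_1,\dots,w_{\rho^*}$ be proportional to $(1+\eps)^\rho$ with sum $1$. Then $w_1+w_2\le1/m$ and $w_{\rho^*}\ge\eps/2$. Define $x(t)=\sum_\rho w_\rho\kappa_\rho(t_0,t)$, where $t_0$ is the first position of the walk.

Each $\kappa_\rho(t_0,t)$ grows by $0$ or $1$ per step. At most one pair straddles $a$, so the length of $[a,b]$ exceeds $\sum_\rho w_\rho\kappa_\rho(a,b)$ by an amount in $[0,1]$. For partner pieces we have $\kappa_{\rho+2}(a,b)\le\kappa_\rho(a',b')$ when $\rho\ge1$. Thus $s\le1+(w_1+w_2)m+(1+\eps)^2s'$, which gives (i).

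The greedy scan that closes each pair as early as possible is optimal for every prefix. It cuts $[a,b]$ into $\kappa_\rho(a,b)+1$ parts of diameter at most $\rho+1$. In (ii) we have $\kappa_{\rho^*}(a,b)\le24A/\eps$, so the diameter is $O(A^3L)\le A^5$. To run the scan, keep for each height the bounding box of the current part. By (W1), a step takes $\Os(1)$ time.
\end{proof}

The \emph{scales} are $\ell_i=12A(4/3)^i$ for $0\le i\le L$. Note that $\ell_L\ge m$. A piece is \emph{short} if its length is at most $\ell_0$, and it has \emph{scale $\ell_i$} if its length lies in $(\ell_{i-1},\ell_i]$.

A \emph{window} $\omega$ consists of a walk, a scale $\ell$, and a multiple $z$ of $\ell/(2A)$ between $0$ and the last clock value of the walk. It gives each position $t$ of that walk a coordinate
\[
\xi_\omega(t)=\lfloor A(x(t)-z)/\ell\rfloor,\quad\text{truncated to }[-10A,10A].
\]
The coordinate grows by $0$ or $1$ per step. The \emph{span} of $\omega$ is the set of positions with $|\xi_\omega|\le5A$. Each position lies in $O(A)$ spans of each scale.

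A window is \emph{centered at $t$} if $z$ is $x(t)$ rounded down to a multiple of $\ell/(2A)$; then $\xi_\omega(t)=0$. A \emph{midpoint} of $[a,e]$ is a position of it whose clock value is within $1/2$ of $(x(a)+x(e))/2$. If $[a,e]$ has scale $\ell$, its \emph{own window} is the window of scale $\ell$ centered at a midpoint. In that window both $-\xi(a)$ and $\xi(e)$ lie in $[A/3,A/2+1]$.

Two windows $\omega,\omega'$ of equal scale are \emph{partners} under a good coupling if $|\xi_\omega(t)-\xi_{\omega'}(t')|\le1$ for all its pairs $(t,t')$. This defines stable functions on windows.

\begin{lemma}\label{lem:partner}
Under a good coupling, every window on one side has a partner on the other side.
\end{lemma}

\begin{proof}
Given $\omega$ with parameters $\ell,z$, choose a pair $(t,t')$ with $|x(t)-z|\le1$. Let $\omega'$, with parameters $\ell,z'$, be centered at $t'$. For any other pair $(s,s')$, the differences $x(s)-x(t)$ and $x(s')-x(t')$ do not have opposite signs. If both are at least $11\ell$ in absolute value, the two coordinates are truncated to the same number. Otherwise the differences are within $33\eps\ell+2$ of each other, by Lemma~\ref{lem:clock}. Then $A(x(s)-z)/\ell$ and $A(x(s')-z')/\ell$ differ by at most $33\eps A+3A/\ell+1/2<1$.
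\end{proof}

\begin{observation}\label{obs:stable}
Start from stable functions and coordinates $\xi_\omega(t)$. Apply negation, addition of integer constants, $\min$ and $\max$. Also allow minimizing or maximizing over the windows of one scale, or over the positions $t$ of the walk, possibly subject to $t\ge a$, $t\le b$ or $t\in[a,b]$. The result is stable. Indeed, fix a good coupling. Every choice of a window or position on one side can be answered by a partner that obeys the corresponding constraint on the other side.
\end{observation}

All functions that we declare stable below are of this form. They are defined on all positions, pieces or windows, even when we evaluate them only on a few.

The next function asks a position $b$ to have a small value of $g$ without having skipped a position with a much smaller value. For a stable $g$, a window $\nu$ and integers $\tau\le\tau'$, let
\begin{align*}
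B_\nu(b)&=\max_{t\le b}\ \min\bigl(\tau-g(t),\ \xi_\nu(t)-1\bigr),\\
\gate^+_\nu(b)&=\max\bigl(B_\nu(b),\ g(b)-\tau',\ -\xi_\nu(b),\ \xi_\nu(b)-A\bigr).
\end{align*}
The mirror image $\gate^-_\nu$ is obtained by reversing the order of positions and negating $\xi_\nu$.

\begin{lemma}\label{lem:gate}
Let $E\ge1$ be an integer, and let $e$ satisfy $g(e)\le\tau-E$ and $E<\xi_\nu(e)\le A$.
\begin{enumerate}
\item[(i)] Some $e_0\le e$ has $\xi_\nu(e_0)\ge1$, $g(e_0)\le\tau$ and $B_\nu(e_0)=0$. Every $b\le e_0$ with $\xi_\nu(b)\ge0$ and $g(b)\le\tau'$ has $\gate^+_\nu(b)\le0$.
\item[(ii)] If $\gate^+_\nu(b)<E$, then $b<e$, $g(b)<\tau'+E$ and $\xi_\nu(b)>-E$.
\end{enumerate}
The mirrored statements hold for $\gate^-_\nu$.
\end{lemma}

\begin{proof}
The function $B_\nu$ is negative at the first position, grows by $0$ or $1$ per step, and satisfies $B_\nu(e)\ge E$. Let $e_0$ be its first zero. There the maximum is attained at $t=e_0$. Both parts follow from the definitions.
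\end{proof}

\subsection{Letters}

A \emph{letter of range $r$} is a stable function $c$ from pieces to $\{0,\dots,r\}$ with the following closure property. For every $\theta<r$, the pairs $(a,b)$ of one walk with $c(a,b)\le\theta$ are closed under coordinatewise minimum and maximum.

A piece is an \emph{occurrence} of $c$ if $c<r$ on it, and $c$ \emph{fits} the piece if $c=0$ on it. The \emph{size} of $c$ is the number of positions that start or end an occurrence. The letter is \emph{sound} if any two of its occurrences have discrete \Frechet{} distance at most $\Delta=22A^5$. The \emph{product} of two letters of equal range is
\[
(cc')(a,e)=\min_{b\in[a,e]}\max\bigl(c(a,b),c'(b,e)\bigr).
\]
We identify a nonempty word with the product of its letters.

\begin{lemma}\label{lem:letters}
The following operations turn sound letters of range $r$ into sound letters:
\begin{enumerate}
\item[(i)] taking a product;
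\item[(ii)] passing to $\clip{r'}{c-\rho}$, where $\rho\ge0$ and $\rho+r'\le r$;
\item[(iii)] taking the maximum with $\clip{r}{g(a)}$, $\clip{r}{g(b)}$ or $\clip{r}{\max_{t\in[a,b]}g(t)}$, for a stable $g$.
\end{enumerate}
Letters can be stored so that each operation takes $\Os(s+1)$ time, where $s$ is the total size of its operands. In the last case of (iii), $g$ is given by the maximal intervals of its sublevel sets. The same bound holds for \emph{propagation}, that is, for computing $a\mapsto\clip{r}{\min_b\max(c(a,b),g(b))}$ or its mirror image. If only pieces inside a given interval are wanted, only the starts and ends in that interval count towards $s$.
\end{lemma}

\begin{proof}
A product has the closure property because one can take the minimum or maximum of the two middle positions. It is sound because couplings can be concatenated. Operation (ii) renames sublevel sets, and (iii) intersects them with sets that have the closure property. Neither creates new occurrences.

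Fix a sublevel set $\Sigma$. Suppose $(a,b_1),(a,b_2),(a',b)\in\Sigma$ and $b_1\le b\le b_2$. Then $(a,b)\in\Sigma$: it is the maximum of $(a',b)$ and $(a,b_1)$ if $a'\le a$, and the minimum of $(a',b)$ and $(a,b_2)$ otherwise. So the ends paired with a start $a$ form an interval $[\mathrm{lo}(a),\mathrm{hi}(a)]$ in the sorted list of all ends. By closure, $\mathrm{lo}$ and $\mathrm{hi}$ are nondecreasing. We store these lists and intervals, and their mirror images, for each of the $r$ thresholds.

For a product, intersect the ends of $c$ with the starts of $c'$. Let $j^-$ and $j^+$ be the extreme elements of this intersection in the interval of $a$. The new interval of $a$ is $[\mathrm{lo}'(j^-),\mathrm{hi}'(j^+)]$, and $a$ is deleted if there are no such elements. Ends are treated symmetrically. The other operations, and restriction to an interval, only filter the lists and trim or search the intervals.
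\end{proof}

\subsection{Stable Splitting}

Suppose each object has several acceptable options. We want to assign it, stably, to little more than one of them on average.

\begin{lemma}\label{lem:split}
Let the objects be the positions, or the windows of one scale, with nonnegative integer weights of total $W\le2^L$. Let $s_1,\dots,s_k\ge0$ be stable \emph{scores}, and let $1\le\beta\le A$ be an integer. There are stable functions $g_1,\dots,g_k$ with values in $\{0,\dots,\beta\}$ such that:
\begin{enumerate}
\item[(i)] if $g_j(o)<\beta$, then $s_j(o)<D\beta$;
\item[(ii)] if some score vanishes at $o$, then some $g_j$ vanishes at $o$;
\item[(iii)] the weights of the sets $\{g_j<\beta\}$ sum to at most $(1+1/H)W$.
\end{enumerate}
On the objects of positive weight, they can be computed in $\Os(1)$ time per pair $(o,j)$ with $s_j(o)<D\beta$.
\end{lemma}

\begin{proof}
Process $j=1,\dots,k$ in order, removing objects along the way. Let $W_j(y)$ be the weight of the remaining objects with $s_j\le y$. Take the least integer $q\ge0$ with
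\[
W_j((2q+2)\beta)\le(1+1/H)\,W_j(2q\beta).
\]
Since $(1+1/H)^{HL}\ge2^L$, we have $q\le HL$. Put $\rho_j=(2q+1)\beta$, remove the objects with $s_j\le\rho_j-\beta$, and define
\[
g_j=\clip{\beta}{\max\Bigl(s_j-\rho_j,\ \max_{i<j}(\rho_i-s_i)\Bigr)}.
\]
If $g_j(o)<\beta$, then $o$ was not removed before step $j$, and $s_j(o)<\rho_j+\beta<D\beta$. This proves (i). It also shows that $\{g_j<\beta\}$ weighs at most $1+1/H$ times the weight removed in step $j$, which proves (iii). For (ii), take the first $j$ with $s_j(o)\le\rho_j$. Scores of $D\beta$ or more need not be inspected.
\end{proof}

\section{The Approximation Algorithm}\label{sec:alg}

\subsection{Skeletons}

\begin{defn}\label{def:skeleton}
Let $r\ge2$ and $S\ge L+2$ be integers, and put $\delta=4HDr$. An \emph{$(r,S)$-skeleton} consists of a stable function $h\le h_*$ from positions to $\{0,\dots,S\delta\}$ and a set of sound letters of range $r$. A position is \emph{live} if $h<S\delta$ there. All occurrences must start and end at live positions. The \emph{loss} of a piece $[a,e]$ is $\max(h(a),h(e))$. Every piece $[a,e]$ of loss $\theta\le(S-2)\delta$ must satisfy the following.
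\begin{itemize}
\item[(P1)] If it is short, some letter fits it.
\item[(P2)] Otherwise, some letter fits a piece $[a',e']\subseteq[a,e]$ of loss at most $\theta+\delta$, such that each \emph{remainder} $[a,a']$ and $[e',e]$ has at most $3/4$ of the length of $[a,e]$.
\end{itemize}
The \emph{size} of the skeleton is the number of live positions plus the total size of its letters.
\end{defn}

After at most $L$ nested applications of (P2), every remainder is short.

\begin{lemma}\label{lem:initial}
An $(r,S)$-skeleton of size $O(m)$ can be computed in $\Os(m)$ time.
\end{lemma}

\begin{proof}
Let $h\equiv0$. Use as centers the apex, with radius $10A^5$, and all points of height at least $8A^5$ in the grid of spacing $A^5$, with radius $2A^5$. A center $z$ with radius $\rho$ gives the \emph{base letter}
\[
\clip{r}{\max_{t\in[a,b]}\lceil\dist(T(t),z)\rceil-\rho}.
\]
Its occurrences stay within $11A^5$ of $z$, so it is sound. Each position lies in occurrences of $O(1)$ base letters. Property (P1) follows from Lemma~\ref{lem:clock}(ii): use the apex if the piece starts at height at most $9A^5$, and the grid point nearest to its start otherwise. For (P2), let $a'=e'$ be a midpoint.
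\end{proof}

Sections~\ref{sec:sieve}--\ref{sec:newletters} turn an $(r,S)$-skeleton of size $N$ into a smaller $(r',S')$-skeleton. The parameters are related by
\begin{equation}\label{eq:params}
\begin{gathered}
\delta'=4HDr',\qquad \mu=S'\delta',\qquad \lambda=D\mu,\qquad \sigma=3HD\lambda,\\
r=(L+1)\sigma,\qquad S=60L^2S'.
\end{gathered}
\end{equation}
In particular $\mu\le\lambda$ and $3\lambda\le\sigma<r<\delta$. We are also given an integer $M\ge1$ with $M^2N\le n^3$. The letters of the given skeleton are called \emph{old}.

\subsection{Finding Anchors or a Small Dictionary}\label{sec:sieve}

The next lemma is the heart of the algorithm. We think of the zeros of $\alpha$ as anchors.

\begin{lemma}\label{lem:sieve}
Let $\ell$ be a scale, and let $\theta\ge0$ be an integer with $\theta+2L\delta\le(S-2)\delta$. In $\Os(M^2N)$ time one can compute a stable function $\alpha$ from positions to $\{0,\dots,\mu\}$, and sound letters of range $\mu$ and total size $\Os(MN)$ whose occurrences have live endpoints, such that:
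\begin{enumerate}
\item[(i)] Only $\Os(N/M)$ positions have $\alpha<\mu$, and they all have $h\le\theta+3L\delta$.
\item[(ii)] For each window $\omega$ of scale $\ell$, either $\alpha$ has a zero with $|\xi_\omega|\le3A/2$, or every piece inside $\{|\xi_\omega|\le A\}$ of length at most $\ell$ and loss at most $\theta$ is fitted by a word of at most $L+1$ of these letters.
\end{enumerate}
\end{lemma}

The proof occupies the rest of this subsection. Put $\theta_i=\theta+2\delta(L-i)$ for $0\le i\le L$.

\subsubsection{The Construction}

A \emph{class} is a stable function $\chi$ from the windows of scale $\ell$ to $\{0,\dots,\mu\}$. Its \emph{members} are the windows with $\chi<\mu$. Its region is described by the stable function
\begin{equation}\label{eq:reg}
\reg_\chi(t)=\min_\omega\max\bigl(\chi(\omega),\ |\xi_\omega(t)|-3A/2\bigr).
\end{equation}
The weight of a window is the part of the skeleton's size contributed by the positions in its span. The weight of a class is the total weight of its members. We process classes recursively and discard those without members. The root is
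\[
\chi(\omega)=\clip{\mu}{\min_t\max\bigl(h(t)-\theta,\ |\xi_\omega(t)|-A\bigr)}.
\]
Each of its members has positive weight, and its total weight is $O(AN)$.

Consider a class $\chi$ of weight $w$. Let $U$ be the set of live positions with $|\xi_\omega|<2A$ for some member $\omega$, so $|U|\le w$. A \emph{type} is a stable function $g$ from positions to $\{0,\dots,3\lambda\}$ that equals $3\lambda$ on positions that are not live. Its \emph{mass} is the number of positions of $U$ with $g<3\lambda$. Define the stable function
\[
G_g(\omega)=\clip{3\lambda}{\min_t\max\bigl(g(t),\ h(t)-\theta_0,\ |\xi_\omega(t)|-A\bigr)}.
\]
The type is \emph{common} if the members with $G_g<\lambda$ weigh more than $w/2$, and \emph{rare} otherwise.

We build dictionaries $\Dict_0\subseteq\Dict_1\subseteq\cdots$ of letters of range $r$ in stages. Each stage has a list of candidate words, with one type per candidate. It \emph{keeps} the candidates whose type is common.

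\smallskip\noindent\emph{Stage $0$.}
The candidates are the old letters $c$, with types $g(t)=\clip{3\lambda}{\min_{b\ge t}c(t,b)}$. The kept letters form $\Dict_0$.

\smallskip\noindent\emph{Stages $(i,1),\dots,(i,H)$, for $i=1,2,\dots$ while $\ell_i\le\ell$.}
Use the gate for the function $h$ with $\tau=\tau'=\theta_i+\delta$. For a word $u$ of at most $H$ letters of $\Dict_{i-1}$, define the stable function
\[
f_u(a)=\clip{\sigma}{\min_{\nu,v,b}\ \max\Bigl(|\xi_\nu(a)+A/2|-1,\ \ (uv)(a,b)-(i-1)\sigma,\ \ \gate^+_\nu(b)\Bigr)}.
\]
Here $\nu$ ranges over windows of scale $\ell_i$, $v$ over words of $H-|u|$ letters of $\Dict_{i-1}$, and $b$ over positions $b\ge a$. Informally, $f_u(a)$ is small if $u$ can be completed to a long step from $a$. For $|u|<H$ we have $f_u=\min_cf_{uc}$.

The candidates of stage $(i,k)$ are the words $uc$, where $c\in\Dict_{i-1}$ and $u$ was kept in stage $(i,k-1)$. For $k=1$, $u$ is empty. Their types are given by Lemma~\ref{lem:split} with $\beta=3\lambda$, weight $1$ on $U$ and $0$ elsewhere, and scores
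\[
\max\bigl(0,\ f_{uc}-(k-1)\sigma/H\bigr).
\]
A position that is not live has $f_{uc}=\sigma$, hence score at least $\sigma/H=D\beta$. So these are indeed types. Each word kept in stage $(i,H)$ becomes a single letter, and adding these letters to $\Dict_{i-1}$ gives $\Dict_i$.

\smallskip
In every stage the masses of the types sum to at most $2w$. The processing of $\chi$ ends in one of two ways.

\smallskip\noindent\emph{Case 1: some stage has more than $M$ common types.}
Stop at the first such stage, and take a common type $g$ of mass at most $2w/M$. Record
\[
\alpha_\chi(t)=\clip{\mu}{\max\bigl(g(t)-2\lambda,\ h(t)-\theta_0-2\lambda,\ \reg_\chi(t)\bigr)}.
\]
The class has the single child $\max(\chi,\clip{\mu}{2\lambda-G_g})$.

\smallskip\noindent\emph{Case 2: all stages are completed.}
For each of the at most $(L+1)M$ letters $c$ in the last dictionary, output the letter
\[
\clip{\mu}{\max\Bigl(c(a,b)-L\sigma,\ \max_{t\in[a,b]}\reg_\chi(t)\Bigr)}.
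\]
It is sound by Lemma~\ref{lem:letters}, since $L\sigma+\mu\le r$. Next apply Lemma~\ref{lem:split} to the windows, giving non-members weight $0$. Use $\beta=\mu$ and the scores $G_g$ of all rare types of all stages. Each resulting function $\psi$ gives a child $\max(\chi,\psi)$.

\smallskip
Finally, $\alpha$ is the minimum of $\mu$ and all the recorded functions $\alpha_\chi$.

\subsubsection{Size and Running Time}

In Case 1, members of the child have $G_g>\lambda$ for a common type $g$. In Case 2, members of a child have $G_g<D\mu=\lambda$ for one rare type $g$. So each child weighs at most $w/2$, and the recursion has depth at most $L$. The children together weigh at most $(1+1/H)w$. Hence all classes together weigh $O(LAN)$.

If $\alpha_\chi(t)<\mu$, then $t\in U$, $g(t)<3\lambda$ and $h(t)<\theta_0+3\lambda\le\theta+3L\delta$. There are at most $2w/M$ such positions. Summing over the classes proves (i). Occurrences of an output letter start and end in $U$, which gives the bound on the total size.

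It remains to process a class in $\Os(M^2w)$ time. On members, $G_g$ depends only on the values of $g$ on $U$. A piece $[a,b]$ that witnesses $f_u(a)<\sigma$ has length at most $2\ell$, so for $a\in U$ it lies in the span of a member. We therefore store the dictionary only on the union of these spans.

Consider a stage $(i,k)$ and a window $\nu$ whose span meets $U$. Positive gate values in the span depend only on its live positions. Starting from the gate, $H-k$ rounds of propagation over all dictionary letters give the minimum over $v$ and $b$. Then $k$ more propagations handle each of the $\Os(M^2)$ candidates. All of this is confined to the span of $\nu$, and each position lies in $O(A)$ such spans. Types are stored as lists of the positions of $U$ where they are below $3\lambda$, and types of mass zero are never touched. Stage $0$, the functions $G_g$ and the calls to Lemma~\ref{lem:split} then fit in the same bound.

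\subsubsection{Correctness}

Let $\omega$ be a window for which a piece as in (ii) exists. Then the root vanishes at $\omega$. Descend through children that vanish at $\omega$ for as long as possible, and let $\chi$ be the last class reached.

Suppose $\chi$ is in Case 1. Its child does not vanish at $\omega$, so $G_g(\omega)<2\lambda$. A position $t$ attaining this value has $|\xi_\omega(t)|\le3A/2$ and $\alpha_\chi(t)=0$, as required.

Suppose $\chi$ is in Case 2. By Lemma~\ref{lem:split}(ii), every rare type has $G_g(\omega)>0$. In other words:
\begin{equation}\label{eq:quiet}
\text{if a type vanishes at some $t$ with $|\xi_\omega(t)|\le A$ and $h(t)\le\theta_0$, its candidate is kept.}
\end{equation}
Since $\reg_\chi$ vanishes on $\{|\xi_\omega|\le A\}$, the following claim finishes the proof of Lemma~\ref{lem:sieve}.

\begin{claim}
Let $\ell_i\le\ell$, and let $[a,e]\subseteq\{|\xi_\omega|\le A\}$ have length at most $\ell_i$ and loss at most $\theta_i$. Then some word of at most $i+1$ letters of $\Dict_i$ has value at most $i\sigma$ on $[a,e]$.
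\end{claim}

\begin{proof}
By \eqref{eq:quiet}, an old letter that fits a piece of loss at most $\theta_0$ inside $\{|\xi_\omega|\le A\}$ belongs to $\Dict_0$. With (P1), this settles $i=0$. Let $i\ge1$. By induction we may assume that $[a,e]$ has scale $\ell_i$. Then every window $\nu$ of scale $\ell_i$ with $|\xi_\nu(a)+A/2|\le\sigma$ satisfies
\begin{equation}\label{eq:e}
A/4-\sigma-1\le\xi_\nu(e)\le A/2+\sigma+1 .
\end{equation}
Also $h(e)\le\theta_i\le\tau-\sigma$. So Lemma~\ref{lem:gate} applies to any such $\nu$, with $E=\sigma$.

We first show that $f_u(a)=0$ for the empty word $u$. Center $\nu$ at a position whose clock value is within $1$ of $x(a)+\ell_i/2$. Then $|\xi_\nu(a)+A/2|\le1$. Lemma~\ref{lem:gate}(i) gives $e_0\in[a,e]$ with $h(e_0)\le\theta_i+\delta$ and $\gate^+_\nu(e_0)\le0$. If $[a,e_0]$ is short, one letter of $\Dict_0$ fits it. Otherwise (P2) splits it into a piece fitted by a letter of $\Dict_0$ and two remainders of length at most $\ell_{i-1}$ and loss at most $\theta_{i-1}$. By induction, a word of at most $2i+1\le H$ letters of $\Dict_{i-1}$ has value at most $(i-1)\sigma$ on $[a,e_0]$. Pad it to $H$ letters with a letter that fits $[e_0,e_0]$. This word, as $v$, shows that $f_u(a)=0$.

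Next, let $u$ be empty or kept in stage $(i,k-1)$, with $f_u(a)\le(k-1)\sigma/H$. Some candidate $uc$ of stage $(i,k)$ has score $0$ at $a$. By Lemma~\ref{lem:split}, the type of some candidate $u'$ vanishes at $a$, and $f_{u'}(a)<k\sigma/H$. By \eqref{eq:quiet}, $u'$ is kept.

After $H$ such steps we have a letter $u\in\Dict_i$ with $f_u(a)<\sigma$. Let $\nu$ and $b$ now denote its witnesses. Then $u(a,b)<i\sigma$. By Lemma~\ref{lem:gate}(ii), we have $b<e$, $h(b)<\theta_i+\delta+\sigma\le\theta_{i-1}$ and $\xi_\nu(b)>-\sigma$. By \eqref{eq:e}, the length of $[b,e]$ is at most $(A/2+2\sigma+2)\ell_i/A\le\ell_{i-1}$. Follow $u$ by the word that the induction hypothesis gives for $[b,e]$.
\end{proof}

\subsection{Choosing the New Live Positions}

Put $\Lambda=4L\delta$. We first combine the scales.

\begin{lemma}\label{lem:gaps}
Let $\theta\ge0$ be an integer with $\theta+\Lambda\le(S-2)\delta$. In $\Os(M^2N)$ time one can compute a function $\alpha$ and letters, of the same kind and total size as in Lemma~\ref{lem:sieve}, such that:
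\begin{enumerate}
\item[(i)] Only $\Os(N/M)$ positions have $\alpha<\mu$, and they all have $h\le\theta+\Lambda$.
\item[(ii)] Every piece of loss at most $\theta$ that contains no zero of $\alpha$ is fitted by a word of at most $15L^2$ letters.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:sieve} at every scale with threshold $\theta+L\delta$. Take the minimum of the functions and the union of the letters. Add $\clip{\mu}{c}$ for every old letter $c$.

Let $[a,e]$ be as in (ii). Split it recursively by (P2). Stop at a remainder if it is short, or if its clock distance to each of $a$ and $e$ is at least three times its length. All losses are at most $\theta+L\delta$. The pieces of scale $\ell_i$ that get split are interior-disjoint and lie within clock distance $4\ell_i$ of $a$ or $e$. So there are at most $10$ of them, and at most $10L$ splits in all.

A short final remainder needs one letter. For any other final remainder, consider its own window. All positions with $|\xi|\le3A/2$ lie in $[a,e]$, so none is a zero of $\alpha$. By Lemma~\ref{lem:sieve}, $L+1$ letters suffice. The total is at most $10L+(10L+1)(L+1)\le15L^2$.
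\end{proof}

The anchors found at threshold $\theta$ may themselves have $h>\theta$, so we use a ladder of thresholds. Let $E=\delta'/4=HDr'$ and $J=3L$. For $j=1,\dots,4S'J$, let $\alpha_j$ be the function of Lemma~\ref{lem:gaps} for $\theta=j\Lambda$. This is allowed because $(4S'J+1)\Lambda\le(S-2)\delta$. Let $\Fam$ be the set of all letters obtained. Define
\[
h'(t)=\min\Bigl(\mu,\ h_*(t),\ \min_j\max\bigl(\lceil j/J\rceil E,\ \alpha_j(t)\bigr)\Bigr).
\]
This function is stable, and $h'\le h_*$. By (W2), only $\Os(N/M+1)$ positions have $h'<\mu=S'\delta'$. These are the new live positions, and all of them were live before. By Lemma~\ref{lem:gaps}(i) and $h\le h_*$, for an integer $s$,
\begin{equation}\label{eq:ladder}
h'(t)\le sE<\mu\quad\Longrightarrow\quad h(t)\le(sJ+1)\Lambda .
\end{equation}

\begin{lemma}\label{lem:bridge}
Let $s\le4S'-2$, and let $a_0\le t\le e_0$ with $h'(a_0),h'(e_0)\le sE$. Then some word of exactly $H$ letters of $\Fam$ fits a piece $[a_1,e_1]$ with $a_0\le a_1\le t\le e_1\le e_0$ and $h'(a_1),h'(e_1)\le(s+1)E$.
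\end{lemma}

\begin{proof}
Apply (P2) repeatedly, always to a remainder containing $t$, until the fitted piece contains $t$ or the remainder is short. By \eqref{eq:ladder} and (P1), this gives a letter that fits a piece $[p^-,p]\subseteq[a_0,e_0]$ containing $t$, of loss at most $(sJ+2)\Lambda$.

We extend this word to the right. Start with $e=e_0$ and $j=sJ+2$. We maintain that the word ends at $p\le e\le e_0$, that $h(p),h(e)\le j\Lambda$, and that $h'(e)\le(s+1)E$. If $[p,e]$ is short, append one letter and stop with $e_1=e$. Otherwise (P2) gives a fitted piece $[q,q']\subseteq[p,e]$ of loss at most $(j+1)\Lambda$.
\begin{itemize}
\item If $[p,q]$ contains a zero of $\alpha_{j+1}$, make this zero the new $e$.
\item If not, append the word that Lemma~\ref{lem:gaps} gives for $[p,q]$ and the letter for $[q,q']$, and make $q'$ the new $p$.
\end{itemize}
Then increase $j$ by $2$. Each iteration shrinks $[p,e]$ to at most $3/4$ of its length, so there are at most $L$ iterations. All indices used for $\alpha$ are thus at most $sJ+2L+1\le(s+1)J$, and the invariants are preserved.

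Extend to the left in the same way. The word has at most $3+2L(15L^2+1)\le H$ letters. Pad it with a letter that fits $[e_1,e_1]$.
\end{proof}

\subsection{Choosing the New Letters}\label{sec:newletters}

There are too many words of $H$ letters to keep them all. We let each window choose one, letter by letter.

\begin{lemma}\label{lem:thin}
Under \eqref{eq:params}, an $(r,S)$-skeleton of size $N$ can be turned into an $(r',S')$-skeleton of size $\Os(N/M+1)$ in $\Os(M^2N+m)$ time.
\end{lemma}

\begin{proof}
We use the function $h'$. Put $\eta(a,b)=\max(h'(a),h'(b))-(S'-1)\delta'$. If $\eta(a,b)<r'$, then $a$ and $b$ are new live positions. For each base letter $c$ of Lemma~\ref{lem:initial}, include $\clip{r'}{\max(c,\eta)}$. This gives (P1), and adds $O(1)$ to the size per new live position.

\smallskip\noindent\emph{Construction.}
Do the following for every $s\in\{1,\dots,4S'-2\}$ and every scale $\ell$. Use the gates for $h'$ with $\tau=sE$ and $\tau'=\tau+E$. For a word $u$ of at most $H$ letters of $\Fam$ and a window $\nu$ of scale $\ell$, let
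\[
F_u(\nu)=\clip{E}{\min_{v,\ a\le b}\ \max\bigl(\gate^-_\nu(a),\ (uv)(a,b),\ \gate^+_\nu(b)\bigr)},
\]
where $v$ ranges over words of $H-|u|$ letters of $\Fam$. This function is stable, and $F_u=\min_cF_{uc}$ for $|u|<H$.

We build a tree of depth $H$. A node at depth $k$ is a word $u$ of $k$ letters together with a stable function $\chi$ from windows to $\{0,\dots,r'\}$. Its members are the windows with $\chi<r'$, and nodes without members are discarded. At the root, $u$ is empty and $\chi=\clip{r'}{F_u}$.

For a window $\nu$, let $w_1(\nu)$ count the old live positions and the starts and ends of letters of $\Fam$ in its span. Let $w_2(\nu)$ count the new live positions in its span. Both are positive on the members of the root. Let $W_1$ and $W_2$ be their totals over those members, and give $\nu$ the weight $w_1(\nu)W_2+w_2(\nu)W_1$.

At a node $(u,\chi)$ of depth $k<H$, apply Lemma~\ref{lem:split} with weight $0$ on non-members. Use $\beta=r'$ and the scores $\max(0,F_{uc}-kDr')$ for $c\in\Fam$. The function $\psi_c$ obtained for $c$ gives the child $(uc,\max(\chi,\psi_c))$. Each leaf $(u,\chi)$ at depth $H$ contributes the letter
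\begin{equation}\label{eq:newletter}
\clip{r'}{\max\Bigl(u(a,b)-E,\ \max_{t\in[a,b]}\reg_\chi(t),\ \eta(a,b)\Bigr)},
\end{equation}
with $\reg_\chi$ as in \eqref{eq:reg}. It is sound by Lemma~\ref{lem:letters}, since $E+r'\le\mu$.

\smallskip\noindent\emph{Size and time.}
The members of all nodes at one depth weigh at most $(1+1/H)^H\cdot2W_1W_2\le6W_1W_2$, counted with multiplicity. Hence their $w_1$-total is at most $6W_1=\Os(MN)$, and their $w_2$-total is at most $6W_2=\Os(N/M+1)$. The second total bounds the size of the letters \eqref{eq:newletter}.

For a node and a member $\nu$, work inside the span of $\nu$. Propagate $\gate^-_\nu$ forward through $u$. Propagate $\gate^+_\nu$ backward for $H-k-1$ rounds over all letters present. One more propagation per letter then yields every value $F_{uc}(\nu)<E$. This takes $\Os(w_1(\nu))$ time. The product for a leaf is computed on the union of its members' spans, within the same total bound.

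\smallskip\noindent\emph{Property (P2).}
Let $[a,e]$ have scale $\ell$ and new loss $\theta\le(S'-2)\delta'$. Take $s=\lceil\theta/E\rceil+1$, so that $\theta+E\le\tau<\theta+2E$. Let $\nu$ be the own window of $[a,e]$, centered at the midpoint $t$. Lemma~\ref{lem:gate}(i) and its mirror image give $a\le a_0<t<e_0\le e$ with $h'(a_0),h'(e_0)\le\tau$. They also show that both gates are at most $0$ at the ends of the piece supplied by Lemma~\ref{lem:bridge}. So the root vanishes at $\nu$.

Suppose a node at depth $k<H$ vanishes at $\nu$ and has $F_u(\nu)\le kDr'$. Then some score vanishes at $\nu$. By Lemma~\ref{lem:split}, some child vanishes at $\nu$ and has $F_{uc}(\nu)<(k+1)Dr'$. We thus reach a leaf $(u,\chi)$ with $\chi(\nu)=0$ and $F_u(\nu)<E$.

Let $[a',e']$ be a witness of $F_u(\nu)<E$. By Lemma~\ref{lem:gate}(ii), it lies inside $[a,e]$, and its new loss is less than $\tau'+E<\theta+\delta'$. Hence the letter \eqref{eq:newletter} fits it. Moreover $\xi_\nu(a')<E$ and $\xi_\nu(e')>-E$. So each remainder exceeds half the length of $[a,e]$ by at most $(E+2)\ell/A\le\ell/50$. As $[a,e]$ is longer than $3\ell/4$, this proves (P2).
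\end{proof}

\subsection{The Decision Procedure}\label{sec:decide}

Let $K=\lceil2\log\log n\rceil$ and $(r_K,S_K)=(2,L+2)$. For $j=K,\dots,1$, obtain $(r_{j-1},S_{j-1})$ from $(r_j,S_j)$ by \eqref{eq:params}. Then $S_{j-1}=60L^2S_j$ and $r_{j-1}=L^{O(1)}S_jr_j$. Therefore $S_0=L^{O(K)}$ and $r_0=L^{O(K^2)}$. We set
\[
A=400HD\,S_0r_0=L^{O(K^2)}=2^{O((\log\log n)^3)}.
\]

\begin{theorem}\label{thm:walks}
For walks $P,Q$ satisfying (W1) and (W2), a deterministic algorithm running in $\Os(m)$ time accepts if $\dD(P,Q)\le1$, and rejects if $\dD(P,Q)>\Delta$.
\end{theorem}

\begin{proof}
Start with the $(r_0,S_0)$-skeleton of Lemma~\ref{lem:initial}, and let $N_0=\Theta(m)$ bound its size. Write the size bound of Lemma~\ref{lem:thin} as $A^c(N/M+1)$. While the current size $N$ is at least $\sqrt{N_0}$, let $y=N_0/N$ and apply Lemma~\ref{lem:thin} with $M=\lceil4A^c\sqrt y\rceil$. Since $M^2N=\Os(m)$, a round takes $\Os(m)$ time.

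We have $N/\sqrt y\ge N_0^{1/4}\ge4A^c$, so the new size is at most $N/(2\sqrt y)$. Thus $y$ grows to at least $2y^{3/2}$, and $\log y\ge(3/2)^{j-1}$ after $j$ rounds. The loop therefore ends within $K$ rounds.

Now $N^2=O(m)$, so we can list all pairs of a letter and a piece that it fits. The whole of $P$ is a piece of loss $0$, because $h\le h_*$. Since $S\ge L+2$, repeated use of (P2) and (P1) shows that some word fits it. A graph search on the live positions finds such a word $u$ with at most $N$ letters. Evaluate $u$ on the whole of $Q$ by propagation, in $\Os(N^2)$ time. Accept if and only if the value is at most $1$.

If $\dD(P,Q)\le1$, then $P$ and $Q$ are partner pieces, and we accept because $u$ is stable. If we accept, then both walks are occurrences of $u$, as $r\ge2$. Since $u$ is sound, $\dD(P,Q)\le\Delta$.
\end{proof}

\section{Extension to Polygonal Curves}\label{sec:curves}

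Let $\pi_1,\pi_2$ be polygonal curves in $\R^d$ with $n$ vertices in total. Cutting their edges into unit steps could create far too many positions. We give every position a height that vanishes on most of each long edge, so that most positions collapse into the apex of the cone.

\subsection{From Curves to Walks}

Let $R=24\Delta$. Add a coordinate with index $0$, equal to zero on both curves. Extend each curve at both ends by a segment of length $R$ in the positive direction of this coordinate. This does not change $\dF$: the new segments can be matched in parallel, and projection removes them.

Cut each edge of norm $y>0$ into $\lceil y\rceil$ equal parts. In this section, positions are the resulting points $Z(t)\in\R^{d+1}$. They are not listed explicitly. For a piece $[a,b]$, let $\bend(a,b)$ be the least \Frechet{} distance between that subcurve and a segment. It cannot decrease when the piece is enlarged.

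For each coordinate $k$, build a balanced search tree on the distinct integers $\lfloor v_k\rfloor$, where $v$ ranges over the vertices of both extended curves. A node has a key $y$ and an open interval $I\ni y$, bounded by the nearest keys of its ancestors or by $\pm\infty$. Define
\begin{align*}
\bent_{k,I}(t)&=\max_{[a,b]\ni t}\ \min\Bigl(\bend(a,b),\ R-\max_{s\in[a,b]}\dist(Z_k(s),I)\Bigr),\\
\steep_k(t)&=\max_{t'}\ \min\Bigl(|Z_k(t')-Z_k(t)|-R,\ \ 30R-\max_{s\text{ between }t,t'}\|Z(s)-Z(t)\|\Bigr),\\
\phi(t)&=\clip{R}{\max\Bigl(Z_0(t),\ \max_{k,\,(y,I)}\min\bigl(R-|Z_k(t)-y|,\ \bent_{k,I}(t),\ \steep_k(t)\bigr)\Bigr)}.
\end{align*}
Here $t'$ lies on the same curve as $t$, the range of $s$ includes $t$ and $t'$, and $(y,I)$ ranges over the nodes of the $k$th tree.

\begin{lemma}\label{lem:heights}
Only $\Os(n)$ positions have $\phi>0$. In $\Os(n)$ time one can list the nonzero values of an integer function $\hat\phi\ge0$ with $\phi-2\le\hat\phi\le\phi$.
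\end{lemma}

\begin{proof}
There are $O(nR)$ positions within distance $30R$ of an endpoint of their edge, and these include the added segments. Let $t$ be any other position with $\phi(t)>0$, witnessed by $k$ and $(y,I)$.

As $\steep_k(t)>0$, the edge of $t$ advances in coordinate $k$ by at least $1/30$ of its norm. So only $O(R)$ of its positions have $|Z_k-y|<R$. As $\bent_{k,I}(t)>0$, an endpoint of the edge has its $k$th coordinate within $R$ of $I$. The intervals on one level of the tree are disjoint and have integer or infinite ends. Hence $O(R\log n)$ nodes qualify for each edge. This lists $\Os(n)$ candidate positions.

For each candidate and each integer $\theta\in[1,R]$ we test whether $\phi\ge\theta$, and we let $\hat\phi$ be the largest $\theta$ that passes, or $0$. Only $O(R)$ keys are relevant. The condition $\steep_k\ge\theta$ is decided exactly, by binary search with range minima and maxima of the vertex coordinates.

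The condition $\bent_{k,I}(t)\ge\theta$ says that the maximal piece around $t$ with $\dist(Z_k,I)\le R-\theta$ has bend at least $\theta$. Only maximal pieces containing a vertex matter. Over all nodes and all $\theta$, they have $\Os(n)$ vertices in total. Let such a piece pass if no segment with integer endpoints is within \Frechet{} distance $\theta+1/2$ of it. There are $R^{O(d)}$ segments to try, each in linear time \cite{AG95}. The piece passes if its bend is at least $\theta+1$, and fails if its bend is less than $\theta$. This gives the stated accuracy.
\end{proof}

\begin{lemma}\label{lem:straight}
If $\phi<R-1$ throughout $[a,e]$, then $\bend(a,e)\le10R$.
\end{lemma}

\begin{proof}
This is clear if the piece stays within $10R$ of $Z(a)$. Otherwise let $t_1$ be its first position with $|Z_k(t_1)-Z_k(a)|\ge10R$ for some $k$. Every $t\in[a,t_1]$ has $\steep_k(t)\ge R$, witnessed by $t'=a$ or $t'=t_1$. Let $[a,b]$ be the longest prefix of $[a,e]$ on which $\steep_k\ge R$.

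We claim that $\bend(a,b)<R$. We may assume that $[a,b]$ contains a vertex. Then the interval $Y=[\min Z_k-1,\max Z_k]$, taken over $[a,b]$, contains a key. The highest node $(y,I)$ with $y\in Y$ has $Y\subseteq I$. Some $t\in[a,b]$ has $|Z_k(t)-y|\le1$. Since $\phi(t)<R-1$, we get $\bent_{k,I}(t)<R-1$, and the claim follows.

Fix a segment within \Frechet{} distance $R$ of $[a,b]$. Its points matched to $a$ and $t_1$ differ by at least $8R$ in coordinate $k$, and by at most $13R$ in norm. So the segment has norm at least $8R$, and advances in coordinate $k$ by at least $8/13$ of its norm.

Suppose $b<e$. Take the point of the segment at distance $8R$ from its end, and let $t'$ be the first position at or after a point matched to it. Then
\[
|Z_k(t')-Z_k(b+1)|\ge64R/13-2R-2\ge2R,
\]
and all positions between $t'$ and $b+1$ lie within $10R+1$ of $Z(b+1)$. Hence $\steep_k(b+1)\ge R$, contradicting the choice of $b$. So $b=e$.
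\end{proof}

\begin{lemma}\label{lem:reduce}
In $\Os(n)$ time one can compute walks $P,Q$ with $\Os(n)$ positions that satisfy (W1) and (W2), such that:
\begin{enumerate}
\item[(i)] if $\dF(\pi_1,\pi_2)\le1$, then $\dD(P,Q)\le1$;
\item[(ii)] if $\dD(P,Q)\le\Delta$, then $\dF(\pi_1,\pi_2)\le41R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Map position $t$ to the point $(Z(t)/6,\hat\phi(t)/6)$ of the cone, and merge consecutive copies of the apex. Merging does not affect $\dD$, so we argue with the unmerged sequences.

Across a pair of any coupling of width at most $2$ between sequences $Z$, the function $\phi$ changes by at most $4$. This follows as in Observation~\ref{obs:stable}. So $\hat\phi$ changes by at most $6$, and the two points of the cone are at distance at most $1$. Coupling a curve with itself shows that $P$ and $Q$ are walks.

Property (W1) holds because $\hat\phi$ takes at most $R+1$ values. The four endpoints have height at least $(R-2)/6>A$. So a position with $h_*\le A$ has $Z(t)$ within $6A$ of the tip of an added segment, and it lies on an added segment. This gives (W2).

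For (i), take a matching of width at most $1$. Whenever one of its two points is at a position, round the other to the nearer end of its current step. The resulting pairs form a chain that mentions every position, hence a coupling of width at most $2$.

For (ii), take a coupling of width at most $\Delta=R/24$ in the cone. Call a pair \emph{high} if one of its positions has $\hat\phi\ge R/2$. The first and last pairs are high. By the definition of the cone metric, a high pair $(t,t')$ has $\|Z(t)-Z(t')\|\le R/4$.

Two consecutive high pairs bound a piece on each curve. The interior positions of these pieces have $\phi<R/2+2<R-1$. By Lemma~\ref{lem:straight}, each piece has bend at most $10R+1$, so it is within $20R+2$ of its own chord. The two chords are within $R/4$ of each other. Thus the pieces have \Frechet{} distance at most $41R$, and concatenation proves (ii).
\end{proof}

\paragraph{The Result.}
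We use one published algorithm to narrow the search. In fixed dimension, and for $\alpha\in[1,n]$, an $O(\alpha)$-approximation of the \Frechet{} distance can be computed in $O((n^2/\alpha)\log^3n)$ time \cite{HKOS23}.

\begin{theorem}\label{thm:main}
Let $d$ be fixed, and let $\pi_1,\pi_2$ be polygonal curves in $\R^d$ with $n$ vertices in total. A deterministic algorithm computes, in time $n\cdot2^{O((\log\log n)^3)}$, a number $V$ with
\[
\dF(\pi_1,\pi_2)\le V\le2^{O((\log\log n)^3)}\cdot\dF(\pi_1,\pi_2).
\]
\end{theorem}

\begin{proof}
Write $\dF=\dF(\pi_1,\pi_2)$. With $\alpha=n$, compute $\gamma$ such that $\dF\le\gamma\le Cn\,\dF$ for a constant $C$. If $\gamma=0$, return $0$. Otherwise consider $\zeta=\gamma/2^i$ for $0\le i\le\lceil\log(Cn)\rceil$. For each $\zeta$, scale the curves by $1/\zeta$ and apply Lemma~\ref{lem:reduce} and Theorem~\ref{thm:walks}, with $m=\Os(n)\le n^2$.

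Every $\zeta\ge\dF$ is accepted, and the last value tried is at most $\dF$. So the smallest accepted $\zeta$ satisfies $\zeta\le2\dF$. Acceptance implies $\dF\le41R\zeta$. Return $V=41R\zeta$, multiplied by $\sqrt d$ for the Euclidean norm. The factor is $O(A^5)$, and the time is $nA^{O(1)}$.
\end{proof}

\subsection{The Discrete \Frechet{} Distance}

\begin{theorem}\label{thm:discrete}
Theorem~\ref{thm:main} also holds for the discrete \Frechet{} distance of two point sequences in $\R^d$.
\end{theorem}

\begin{proof}
Turn each sequence into a curve in $\R^{d+1}$. Join consecutive points $(p,0)$ and $(p',0)$ through the peak $((p+p')/2,\|p-p'\|/2)$. Let $\dF$ be the \Frechet{} distance of these curves and $\dD$ the discrete distance of the sequences. We show that $\dF\le\dD\le2\dF$.

Each step of an optimal coupling pairs two such tents, one of which may be a single point. Their corresponding vertices are within $\dD$ of each other. So $\dF\le\dD$.

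Conversely, an optimal matching pairs each original point with points whose last coordinate is at most $\dF$. Such a point is within $\dF$ of the nearer foot of its tent. Rounding to that foot gives a chain that mentions all original points, hence a coupling of width at most $2\dF$.
\end{proof}

\section{Conclusions}\label{sec:concl}

Arbitrary curves admit a quasi-polylogarithmic approximation of their \Frechet{} distance in quasi-polylogarithmic time per vertex. The result is asymptotic. We have not tried to optimize the exponents, and the algorithm is not meant to be practical.

\paragraph{Open problems.}
We do not obtain a polylogarithmic factor, or a running time of $n\log^{O(1)}n$. Both bounds come from the recurrence $r_{j-1}=L^{O(1)}S_jr_j$ over $O(\log\log n)$ rounds. Removing the factor $S_j$ would lower the exponent from $3$ to $2$. Reaching a polylogarithmic factor along these lines would require rounds that lose only a constant factor each. It would also be interesting to know whether a factor polynomial in $1/\eps$ is possible in $O(n^{1+\eps})$ time.

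\end{document}
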